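# The random-cluster model on the hypercube at criticality and a tilted multiplicative coalescent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random-cluster model is bond percolation reweighted by a factor $q$ for each cluster. For $q=1$, the cluster sizes in the critical window converge to the standard multiplicative coalescent. This is due to Aldous on the complete graph, and to Blanc-Renaudie, Broutin and Nachmias on the hypercube. For $1<q<2$ the edges are dependent and there is no spin system behind the model, and the critical window has been understood only on the complete graph.

We determine the critical window and the scaling limit on the hypercube for every $q\in(1,2)$. With $n$ vertices, the window has relative width $n^{-1/3}$, and the cluster sizes divided by $n^{2/3}$ converge in $l^2$. The limit is the standard multiplicative coalescent $\mathbf X$, reweighted by a renormalized form of $\exp\{\frac{q-1}{2}\int\|\mathbf X(s)\|^2ds\}$. The same holds on a class of transitive graphs described by random walk conditions. The proof adapts the scheme of Bhamidi, Budhiraja and Wang for the Bohman–Frieze process: we establish regularity of the cluster sizes just below the window, and cross the window by comparison with the coalescent.

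**Key words:** random-cluster model, hypercube, critical window, multiplicative coalescent, Feynman–Kac formula.

**MSC subject classification.** 60K35, 05C80, 82B27.

## 1 Introduction

The phase transition of the Erdős–Rényi random graph is expected to describe a wide range of percolation models on large, high-dimensional graphs. When the edges are independent, or are added one at a time by a simple rule, this has been confirmed in many cases. Much less is known for equilibrium models with dependent edges. The basic example is the random-cluster model [15], in which a percolation configuration with $k$ clusters receives the additional weight $q^k$.

On the complete graph with $n$ vertices, edge parameter $p=q\beta/n$ and $q<2$, the work of Bollobás, Grimmett and Janson [9] and of Luczak and Łuczak [18] gives the following picture.

(a) **Subcritical regime:** for $\beta<1$, the largest cluster has order $\log n$.

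(b) **Supercritical regime:** for $\beta>1$, it has order $n$.

(c) **Critical regime:** for $\beta=1+O(n^{-1/3})$, it has order $n^{2/3}$.

For $q=1$ and $\beta=1+\lambda n^{-1/3}$, Aldous [3] proved that the ordered cluster sizes, divided by $n^{2/3}$, converge to the state $\mathbf X(\lambda)$ of the *standard multiplicative coalescent*. The convergence takes place in
$$l^2_\downarrow=\Big\{x_1\ge x_2\ge\dots\ge0:\ \sum_i x_i^2<\infty\Big\}.$$
The same limit was obtained for percolation on the hypercube $\{0,1\}^d$ in [7], following [10, 16], and on high-dimensional tori in [8].

These results leave open what happens on such graphs when $q\neq1$. To our knowledge, even the order $n^{2/3}$ was not known on the hypercube for any $q\in(1,2)$. There are two obstacles. First, the BK inequality, on which the percolation proofs rest, fails for $q>1$. Second, one cannot raise $p$ by sprinkling independent edges, because raising $p$ also reweights the edges already present.

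Our main result, Theorem 2.2, gives the scaling limit for all $q\in(1,2)$. We follow the plan by which Bhamidi, Budhiraja and Wang [5] treated the Bohman–Frieze process. They verify three regularity conditions on the component sizes at a barely subcritical time, and then show that the later evolution is close to a multiplicative coalescent. We apply this plan to the family of measures indexed by $\beta$. The later evolution turns out to be a multiplicative coalescent with a Feynman–Kac weight, and the weight survives in the limit.

**Organization of the paper:** Section 2 defines the model and states the results, and Section 3 relates them to earlier work. Section 4 states three propositions on which the proof rests. Section 5 develops the tools, Sections 6 and 7 prove the propositions, and Section 8 deduces the theorem.

## 2 The random-cluster model

Throughout, $q\in(1,2)$ is fixed and $r=q-1$. We consider a sequence of connected vertex-transitive graphs with vertex set $V$, $|V|=n\to\infty$, and degree $d=d(n)\ge3$. Let $P$ be the transition matrix of simple random walk.

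For $\beta\ge0$ put $p=1-e^{-q\beta/d}$. The measure $\phi_\beta$ gives a set $\mathcal E$ of open edges probability proportional to
$$\big(p/(1-p)\big)^{|\mathcal E|}\,q^{k(\mathcal E)},$$
where $k(\mathcal E)$ is the number of clusters. We write $E_\beta$ for expectation and $\mathcal C=\mathcal C_u$ for the cluster of a vertex $u$. The susceptibility $\chi=\chi(\beta)=E_\beta|\mathcal C|$ increases continuously from $1$ to $n$. Let $\mathbf C_n\in l^2_\downarrow$ be the ordered cluster sizes divided by $n^{2/3}$. For $\mathbf x\in l^2_\downarrow$ put $S_k(\mathbf x)=\sum_ix_i^k$.

Let $P_t(x,y)$ be the probability that non-backtracking random walk from $x$ is at $y$ after $t$ steps. We assume that there are integers $1\le t_0=n^{o(1)}$ such that, with $\ell=\sum_{t=0}^{t_0+1}P_t$,

- **(H1)** $\max_{x,y}\frac12(P_{t_0}+P_{t_0+1})(x,y)\le(1+o(1))/n$;
- **(H2)** $\max_{x,y}(P\ell^4)(x,y)\to0$;
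- **(H3)** $t_0\max\ell^2(x,y)\to0$, the maximum being over $x\ne y$ with a common neighbour.

Powers of kernels are always matrix powers.

**Lemma 2.1.** *Conditions (H1)–(H3) hold for the hypercube. They also hold if $d/(\log n)^4\to\infty$ and the nontrivial eigenvalues of $P$ stay bounded away from $\pm1$.*

The lemma is proved in Section 6.1. Its second case includes complete graphs and Cartesian powers of a complete graph with a fixed exponent.

### 2.1 Main results

In the multiplicative coalescent, blocks of masses $x_i$ and $x_j$ merge at rate $x_ix_j$. It is a Feller process on $l^2_\downarrow$. In its standard version $(\mathbf X(\lambda))_{\lambda\in\mathbb R}$, the vector $\mathbf X(\lambda)$ has the law of the ordered lengths of the excursions of $B(t)+\lambda t-t^2/2$ above its running minimum, where $B$ is a Brownian motion [3]. Put $\rho(s)=1/\max(1,|s|)$ and
$$\Gamma(\lambda)=\exp\Big\{\frac{q-1}2\int_{-\infty}^\lambda\big(\|\mathbf X(s)\|^2-\rho(s)\big)\,ds\Big\}.\tag{2.1}$$

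**Theorem 2.2.** *Let $1<q<2$. The integral in (2.1) converges absolutely almost surely, and $\mathbb E\,\Gamma(\lambda)<\infty$ for all $\lambda$.*

*On the hypercube, and on every sequence satisfying (H1)–(H3), there are numbers $\beta_c=\beta_c(n,q)\to1$ with the following property. For every $\lambda\in\mathbb R$ and every bounded continuous $F:l^2_\downarrow\to\mathbb R$,*
$$E_{\beta_c+\lambda n^{-1/3}}F(\mathbf C_n)\longrightarrow\frac{\mathbb E[\Gamma(\lambda)F(\mathbf X(\lambda))]}{\mathbb E\,\Gamma(\lambda)}.$$
*On the hypercube the corresponding edge parameter is $p_c=q/(d+q-2)+O(d^{-3})$.*

The limit law is equivalent to that of $\mathbf X(\lambda)$. In particular, for each fixed $i$, the $i$-th largest cluster has order exactly $n^{2/3}$. The theorem also describes the whole window.

**Corollary 2.3.** *Under $\phi_\beta$, the size of the largest cluster divided by $n^{2/3}$ tends in probability to $0$ if $n^{1/3}(\beta-\beta_c)\to-\infty$, and to $\infty$ if $n^{1/3}(\beta-\beta_c)\to+\infty$.*

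## 3 Discussion

(a) **The two-step scheme:** The plan of the proof is taken from [5], which builds on Aldous [3] and Aldous and Pittel [4]. Our Proposition 4.1 is the counterpart of the regularity statement in [5], and the semimartingale analysis of $1/S_2$ in Lemma 8.1 is modelled on theirs. For the Bohman–Frieze process, the approximate merging rates can be read off from the definition. Here they are the main difficulty.

(b) **Percolation on the hypercube:** The order $n^{2/3}$ for $q=1$ was proved in [10]. The use of uniform mixing of non-backtracking walk, and conditions of the type (H1)–(H3), come from van der Hofstad and Nachmias [16]. Blanc-Renaudie, Broutin and Nachmias [7] compare, in $l^2$, the number of edges between two clusters with the product of their sizes. We use that idea in Section 7.2. The covariance term of Section 7.3 has no counterpart at $q=1$.

(c) **Other values of $q$:** On the complete graph, Martin and Yeo [19] found the scaling limit for uniform forests, which correspond to $q\to0$. On infinite lattices, sharpness of the transition is known for all $q\ge1$ [12]. Recent high-dimensional results such as [11, 13] cover percolation and the Ising model, but not intermediate $q$.

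(d) **The limit:** In the augmented coalescent of [6], cycles are created at rate $\|\mathbf X(s)\|^2/2$. Thus $\Gamma(\lambda)$ is a renormalized conditional expectation of $q$ raised to the number of cycles. The critical hypercube configuration also contains a very large number of short cycles. The theorem says that these affect only the position of the window.

(e) **Correlation inequalities:** The inequalities of Section 5.2 are classical for $q=1$ [1, 2] and for $q=2$ [14, 17, 20]. We need them as tools for intermediate $q$ and know of no published proof, so we give one. The triangle argument in Lemma 6.2 is that of Aizenman and Newman [2]. The differential inequality in Section 6.3 has the form introduced by Aizenman and Barsky [1].

(f) **What is not covered:** We do not treat $q<1$, where the FKG inequality fails, or $q\ge2$, where the complete graph already behaves differently [9, 18]. Condition (H2) forces $d\to\infty$, so nearest-neighbour tori of fixed dimension are excluded.

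## 4 Proof idea

For $1\le\omega\le n^{1/3}$ define $\beta_\omega$ by $\chi(\beta_\omega)=n^{1/3}/\omega$, and put
$$I_\omega=[\beta_\omega,\ \beta_\omega+2\omega n^{-1/3}].$$
We will take $\beta_c$ to be the midpoint of $I_{\omega_n}$, where $\omega_n\to\infty$ slowly. The first step concerns the left endpoint.

**Proposition 4.1.** *Let $\omega_n\to\infty$ with $\omega_n\le\log n$. Under $\phi_{\beta_{\omega_n}}$, the vector $\mathbf x=\mathbf C_n$ satisfies, in probability,*
$$\frac{S_3}{S_2^3}\to1,\qquad\frac1{S_2}-\omega_n\to0,\qquad\frac{x_1}{S_2}\to0.$$

Next we need bounds throughout the window. This is where the strict inequality $q<2$ enters.

**Proposition 4.2.** *There is a constant $\omega_0$ such that, for each fixed $\omega\ge\omega_0$, we have $\sup_{I_\omega}\chi=O(n^{1/3})$ and*
$$\lim_{\epsilon\to0}\limsup_{n\to\infty}\sup_{\beta\in I_\omega}n^{-1/3}E_\beta\big[|\mathcal C|;\,|\mathcal C|\le\epsilon n^{2/3}\big]=0.$$

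Let $\pi$ be the partition into clusters, and let $\pi^{uv}$ be obtained from it by merging the blocks of $u$ and $v$. For a function $F$ of $\pi$ put
$$\mathcal D_{uv}F=E[F(\pi^{uv})-F(\pi)]+r\,\mathrm{Cov}(F,\mathbf 1_{u\leftrightarrow v}).\tag{4.1}$$
We will see that $\frac{d}{d\beta}E_\beta F=\sum_{\{u,v\}}P(u,v)\mathcal D_{uv}F$. The third proposition says that $P(u,v)$ may be replaced here by $1/n$. Write $D(u,v)=P(u,v)-1/n$. Call $F$ *regular* if, for all $\pi,u,v$,
$$|F(\pi^{uv})-F(\pi)|\le n^{-4/3}|\mathcal C_u||\mathcal C_v|.$$

**Proposition 4.3.** *Fix $\omega\ge\omega_0$. Uniformly over $\beta\in I_\omega$ and regular $F$,*
$$\sum_{\{u,v\}}D(u,v)\,\mathcal D_{uv}F=o(n^{1/3}).$$

After this replacement, the first term of (4.1) gives the generator of the multiplicative coalescent and the second gives the potential $\frac r2S_2$. The proof is arranged as follows.

- Section 5 proves a monotonicity property that replaces the BK inequality. It also constructs an exploration process in which covariances can be computed.
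- Section 6 compares the two-point function with non-backtracking walk and proves Propositions 4.1 and 4.2.
- Section 7 shows that the two-point function stays nearly flat at long range during the exploration, and deduces Proposition 4.3.
- Section 8 controls the Feynman–Kac weight near time $-\infty$ and completes the proof.

## 5 Correlation inequalities and an exploration process

### 5.1 Notation

The letter $C$ denotes constants that do not depend on $n$. For a function $f$ and a kernel $J$ we write $f(A)=\sum_{x\in A}f(x)$ and $J(x,A)=\sum_{y\in A}J(x,y)$, and similarly $J(A,B)$. Sums over $K$ run over clusters.

In this section $V$ is any finite set and $J\ge0$ is any symmetric kernel with zero diagonal. For $W\subset V$ and a field $h\in[0,\infty)^W$, add a vertex $\star$ with $J(w,\star)=h_w$. The measure $\phi=\phi_{W,h}$ gives a set $\mathcal E$ of edges on $W\cup\{\star\}$ the probability
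$$Z^{-1}q^{k(\mathcal E)}\prod_{e\in\mathcal E}(e^{qJ(e)}-1).$$
Thus $\phi_\beta$ corresponds to $J=\beta P$, $W=V$ and $h=0$. Put $\tau_W(x,y)=\phi_{W,0}(x\leftrightarrow y)$, extended by zero outside $W$, and $\tau=\tau_V$.

We use the following standard facts [15, Chapter 3].

- The measure satisfies the FKG inequality and is stochastically increasing in $J$ and $h$.
- Given all other edges, $e$ is open with probability at least $\hat p_e=(e^{qJ(e)}-1)/(e^{qJ(e)}+r)$.
- Given the vertex set of one cluster, the rest of the configuration follows the model on the remaining vertices.

Raising $J(u,v)$ by $t$ amounts to adding a parallel edge of weight $b=e^{qt}-1$. Opening this edge multiplies the weight of a configuration by $b$ if $u\leftrightarrow v$, and by $b/q$ otherwise. Hence, for any function $F$ of the partition,
$$\frac{\partial(Z\,EF)}{\partial J(u,v)}=Z\,E[F(\pi^{uv})+r\mathbf 1_{u\leftrightarrow v}F(\pi)].\tag{5.1}$$
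In particular $\partial\log Z/\partial J(u,v)=1+r\phi(u\leftrightarrow v)$ and $\partial EF/\partial J(u,v)=\mathcal D_{uv}F$.

Let $m_x=\phi(x\leftrightarrow\star)$, $a_x=1+rm_x$ and $\partial_x=\partial/\partial h_x$. A superscript $w$ denotes the limit $h_w\to\infty$. This is the model $(W\setminus w,\,h+J(w,\cdot))$, with $w$ identified with $\star$. For any quantity $Q$ put $\Delta_wQ=Q^w-Q$. The parallel edge argument, applied to the pair $(w,\star)$, gives
$$E_{h+t\mathbf 1_w}F-E_hF=\frac{b\,a_w}{q+b\,a_w}\Delta_wEF,\qquad\partial_wEF=a_w\Delta_wEF.\tag{5.2}$$

Finally, define
$$T(x,y)=\phi(x\leftrightarrow y\not\leftrightarrow\star),\qquad N(x,y)=\phi(x\leftrightarrow y)-m_xm_y,\qquad G(x,y)=\partial_ym_x,$$
where connections may pass through $\star$. The covariance of the events $x\leftrightarrow\star$ and $y\leftrightarrow\star$ equals $N-T$, so $N\ge T$. By (4.1),
$$G=T+r(N-T)=rN+(1-r)T.\tag{5.3}$$
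All three kernels are symmetric, and they equal $\tau_W$ at $h=0$.

### 5.2 A monotonicity property

**Lemma 5.1.** *The kernels $T$, $N$ and $G$ are nonincreasing in each $h_x$. In particular, $0\le T\le G\le N\le\tau_W$.*

**Proof:** Conditioning on the cluster of $\star$ gives $T=E\,\tau_{W\setminus\mathcal C_\star}$, the mean of a decreasing function. So $T$ is nonincreasing. By (5.3) it remains to show that $N_x:=\partial_xN\le0$. We use induction on $|W|$.

Fix $w$ and write $\delta_x=\Delta_wm_x\in[0,1]$, so that $G(x,w)=a_w\delta_x$. By (5.2),
$$N_w(u,v)=a_w\big(\Delta_wN(u,v)+\delta_u\delta_v\big).\tag{5.4}$$
Differentiate in $h_x$, and use $\partial_xN_w=\partial_wN_x$:
$$\partial_wN_x(u,v)=r\delta_xN_w(u,v)+a_w\Delta_wN_x(u,v)+a_w\delta_v\Delta_wG(x,u)+a_w\delta_u\Delta_wG(x,v).$$
Here $N_x^w(u,v)\le0$. Indeed, it vanishes if $w\in\{x,u,v\}$, and otherwise the induction hypothesis applies. Since $0\le r\le1$ and $\Delta_wT\le0$, equations (5.3) and (5.4) give $a_w\Delta_wG\le rN_w$. Therefore
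$$\partial_wN_x(u,v)\le-a_wN_x(u,v)+r\big[\delta_xN_w(u,v)+\delta_vN_w(x,u)+\delta_uN_w(x,v)\big].$$
At $h=0$ every $N_x(u,v)$ vanishes, because $m=0$ and joining $x$ to an isolated $\star$ changes no connection in $W$.

Let $y(t)$ be the largest positive part of the numbers $N_x(u,v)$ at the field $th$. Integrating the last inequality along this ray, with an integrating factor, gives $y(t)\le3\|h\|_1\int_0^ty(s)\,ds$. By Gronwall's lemma, $y\equiv0$. ∎

**Corollary 5.2.** *The following hold.*

*(i) $\partial m_x/\partial J(u,v)=\partial_x\phi(u\leftrightarrow v)\le G(x,u)m_v+G(x,v)m_u$.*

*(ii) $\partial\tau(x,y)/\partial J(u,v)\le\tau(x,u)\tau(v,y)+\tau(x,v)\tau(u,y)$.*

*(iii) $\tau_W(x,y)-\tau_{W\setminus A}(x,y)\le\sum_{a\in A}\tau_W(x,a)\tau_W(a,y)$.*

*(iv) $\phi_{W,0}(y,z\in\mathcal C_x)\le\sum_a\tau_W(x,a)\tau_W(y,a)\tau_W(z,a)$.*

*(v) For $v\in W$ and $y\neq v$,*
$$0\le\sum_z\hat p_{vz}\tau_{W\setminus v}(z,y)-\tau_W(v,y)\le\sum_{z\ne z'}\hat p_{vz}\hat p_{vz'}\sum_a\tau(z,a)\tau(z',a)\tau_W(a,y).$$

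**Proof:** (i) The equality is the symmetry of the second derivatives of $\log Z$. The inequality is $\partial_xN\le0$.

(ii) Let $y$ play the role of $\star$. If $y\notin\{u,v\}$, use (i) and $G\le\tau$. If $v=y$, the derivative is $G(x,u)$.

(iii) For $A=\{a\}$, let $a$ play the role of $\star$. The claim is then $N\le\tau_{W\setminus a}$. In general, remove the vertices of $A$ one at a time.

(iv) The left side equals $E[\tau_W(y,z)-\tau_{W\setminus\mathcal C_x}(y,z)]$. Apply (iii).

(v) Let $v$ play the role of $\star$, and switch on its edges one at a time. By (5.2), the edge $vz$ raises $m_y$ by $bG(y,z)/(q+ba_z)\le\hat p_{vz}\tau_{W\setminus v}(z,y)$. This gives the first inequality. For the second, $\phi_{W,0}$ dominates $\phi_{W\setminus v,0}$ with the edges $vz$ added independently with probabilities $\hat p_{vz}$. Apply Bonferroni's inequality and (iv). ∎

### 5.3 The exploration process

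A *state* is a pair $(W,h)$ with $0\le h\le J(\cdot,A)$ on $W$, where $A=V\setminus W$. We identify $\star$ with $A$. Thus $\phi_{W,h}$ defines a random partition of $V$, with $m=1$ and $G=0$ on $A$. For a function $F$ of the partition, let $F(W,h)$ denote its mean.

The state evolves as follows until $h=0$.

- Let $w_t$ be the first vertex of $W_t$, in a fixed order, at which the field is positive. Decrease the field at $w_t$ at unit speed.
- At rate $a_{w_t}$, move $w_t$ from $W_t$ to $A_t$ and add $J(w_t,\cdot)$ to the field.

The duration and the number of jumps are bounded. Let $(\mathcal F_t)$ be the filtration. By (5.2), $F(W_t,h_t)$ is a martingale for every $F$. Hence $A_\infty$ has the law of the block containing $A_0$, and $F(W_\infty,0)$ is the conditional mean of $F$ given that block. Also,
$$\int\mathbf 1_{w_t=y}\,dt\le J(y,A_\infty).\tag{5.5}$$
Here and below, time integrals run over the duration of the exploration.

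The initial state $(V\setminus u,J(u,\cdot))$ represents $\phi_{V,0}$. In that case we write $\mathcal C=A_\infty$, and (5.5) is an equality for $y\notin\mathcal C$. For $f\ge0$, the martingale $E[f(\mathcal C)\mid\mathcal F_t]$ jumps upward by $(G_tf)(w)/a_w\le(\tau f)(w)$ when $w$ is added. Taking the expected covariation of two martingales gives, for all $F$ and $f$,
$$\mathrm{Cov}(F,f(\mathcal C))=E\int(\Delta_{w_t}F)(W_t,h_t)\,(G_tf)(w_t)\,dt.\tag{5.6}$$

**Lemma 5.3.** *Suppose that the row sums of $\tau$ are at most $\chi$. Under $\phi_{V,0}$:*

*(i) $E[|\mathcal C|^ke^{|\mathcal C|/(4\chi^2)}]\le C_k\chi^{2k-1}$ for $k\ge1$.*

*(ii) $E|\mathcal C|^2\le\chi^3+\chi^2$. For $f\ge0$ and $k=1,2$, we have $E[|\mathcal C|^kf(\mathcal C)]\le C\chi^{2k-1}\|\tau^2f\|_\infty$.*

*(iii) If $\psi\ge0$ and $\psi(j)/j$ is nondecreasing, then*
$$\mathrm{Var}\sum_K\psi(|K|)\le E\sum_K\psi(|K|)^2,\qquad E\prod_K\big(1+\psi(|K|)\big)\le\exp E\sum_K\psi(|K|).$$

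**Proof:** (i) The martingale $M_t=\chi^{-2}E[|\mathcal C|\mid\mathcal F_t]$ has fewer than $|\mathcal C|$ jumps, each in $[0,1/\chi]$. Its stochastic exponential $e^{M_\infty-M_0}\prod(1+\Delta M)e^{-\Delta M}$ has mean one. Since $(1+j)e^{-j}\ge e^{-j^2/2}$ for $j\ge0$, we get $Ee^{|\mathcal C|/(2\chi^2)}\le e^{1/\chi}\le1+2/\chi$. Now use $y^ke^{y/4}\le C_k(e^{y/2}-1)$.

(ii) Apply the product rule to martingales $M^i_t=E[f_i(\mathcal C)\mid\mathcal F_t]$ with $f_i\ge0$. Apart from a martingale, it produces at each jump the terms $\prod_{i\in S}\Delta M^i\prod_{i\notin S}M^i_{t-}$ with $|S|\ge2$. The jumps are upward, so by FKG the last product is at most $E[\prod_{i\notin S}f_i(\mathcal C)\mid\mathcal F_t]$. With $f_S=\prod_{i\in S}\tau f_i$, this gives
$$E\prod_if_i(\mathcal C)\le\prod_i(\tau f_i)(u)+\sum_{|S|\ge2}E\Big[f_S(\mathcal C)\prod_{i\notin S}f_i(\mathcal C)\Big].$$
The choice $(1,f)$ yields $E[|\mathcal C|f(\mathcal C)]\le\chi(\tau f+\tau^2f)(u)$. Since $\tau f\le\tau^2f$, this proves the first claim and the case $k=1$. The choice $(1,1,f)$ yields
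$$E[|\mathcal C|^2f(\mathcal C)]\le2\chi^2\|\tau^2f\|_\infty+\chi^2E[|\mathcal C|f(\mathcal C)]+2\chi E[|\mathcal C|(\tau f)(\mathcal C)].$$
Now use the case $k=1$ and $\|\tau^3f\|_\infty\le\chi\|\tau^2f\|_\infty$.

(iii) The mean of $\sum_K\psi(|K|)=\sum_x\psi(|\mathcal C_x|)/|\mathcal C_x|$ can only decrease when vertices are removed. Condition on one cluster at a time. It follows that the expected sum of $\prod_{i\le k}\psi(|K_i|)$ over ordered $k$-tuples of distinct clusters is at most $(E\sum_K\psi(|K|))^k$. Both claims follow. ∎

The next lemma writes $G$ as a positive mixture of two-point functions without a field. It will let us transfer estimates from $\tau_W$ to $G$.

**Lemma 5.4.** *Run the exploration from a state $(W,h)$, and let $w\in W$. There is a random function $k\ge0$ on $V$ such that $g=\tau_{W_\infty}k$ and $H(z,z')=E[\mathbf 1_{z\in A_\infty}g(z')]$ satisfy*
$$G(\cdot,w)=Eg,\qquad H(z,z')\le\tau(w,z)m_{z'}+\tau(w,z')m_z,$$
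$$Ek(y)\le\mathbf 1_{y=w}+\sum_zJ(z,y)H(z,y).$$
*Here $G$ and $m$ refer to the initial state.*

**Proof:** Let $k_0=\mathbf 1_w$, and let $k_t(w_t)$ increase at speed $r(G_tk_t)(w_t)/a_{w_t}$, the other coordinates staying fixed. Write $\partial_k=\sum_{x\in W_t}k(x)\partial_x$. Differentiating the identity $\partial_vF=a_v\Delta_vF$ gives
$$\partial_v\partial_kF=\frac{r(Gk)(v)}{a_v}\,\partial_vF+a_v\Delta_v\partial_kF.$$
With $v=w_t$, this says that $\partial_{k_t}F(W_t,h_t)$ is a martingale. At the final state the field is zero, and $\partial_xF$ is the mean change of $F$ when $x$ is joined to $A_\infty$. Put $k=k_\infty$.

For $F=\mathbf 1_{v\leftrightarrow\star}$ we obtain $G_tk_t=E[g\mid\mathcal F_t]$, which gives the first claim. For $F=\mathbf 1_{z\leftrightarrow z'}$ we obtain $\partial_w\phi(z\leftrightarrow z')=H(z,z')+H(z',z)$. The second claim follows from the inequality in Corollary 5.2(i), which is an equality if $z$ or $z'$ lies in $A$. Finally,
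$$Ek(y)-\mathbf 1_{y=w}\le E\int\mathbf 1_{w_t=y}\,E[g(y)\mid\mathcal F_t]\,dt\le E[J(y,A_\infty)g(y)]$$
by (5.5). ∎

## 6 Analysis of the susceptibility: Proofs of Propositions 4.1 and 4.2

From now on $J=\beta P$, unless stated otherwise.

### 6.1 Comparison with non-backtracking walk

The kernels $P_t$ are polynomials in $P$, so they are symmetric and commute. Counting paths gives $P_{t+1}\le\frac d{d-1}PP_t$. Hence $\ell\le I+2P\ell$ and $\ell^j\le I+2jP\ell^j$. By (H2), the entries of $\ell^3$ are bounded and the off-diagonal entries of $\ell$ tend to zero.

**Proof of Lemma 2.1:** On the hypercube, (H1) holds with $t_0=O(d\log d)$ by [16, Lemma 7.1]. For $j\le4$,
$$\ell^j\le\sum_{k\le4(t_0+1)}(k+1)^3e^{k/(d-1)}P^k,$$
and the coefficients sum to $d^{O(1)}$. The largest entry of $P^k$ is nonincreasing in $k$, and it is at most $(2i-1)!!\,d^{-i}$ for $k=2i$. So the terms with $k$ above a large constant contribute $O(d^{-2})$. The remaining terms contribute $O(1/d)$ to $P\ell^4$, which gives (H2). For $x,y$ at distance two, $P^k(x,y)\le3d^{-2}$ for all $k$. Thus $\ell^2(x,y)=O(d^{-2})$, which gives (H3).

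In the second case take $t_0=\lceil C\log n\rceil$. Then (H1) follows from $P_t\le e^{t/(d-1)}P^t$. Conditions (H2) and (H3) follow from $P\ell^j\le(t_0+2)^j/d$. ∎

Let $\varepsilon_n$ be $n^{-1/4}$ plus the maximum in (H3), so that $t_0\varepsilon_n\to0$. Let $\hat p$ be the common value of $\hat p_e$ on the edges of the graph. Put
$$\theta=(d-1)\hat p,\qquad\nabla=(\tau P\tau^2)(u,u).$$
Given $y\in W=V\setminus A$, write $g=\tau_W(\cdot,y)$. For a directed edge $(x,v)$ put
$$\vec g(x,v)=\tau_{W\setminus x}(v,y),\qquad\mathcal B\vec g(x,v)=\frac1{d-1}\sum_{z\sim v,\,z\ne x}\vec g(v,z).$$
By Corollary 5.2(iii),
$$0\le g(v)-\vec g(x,v)\le\tau(v,x)g(x).\tag{6.1}$$

**Lemma 6.1.** *Fix $\Lambda$. For large $n$, uniformly over $\beta$ with $\chi\le\Lambda n^{1/3}$,*
$$\tau\le C\ell+C\chi/n,\qquad\tau^2\le C\ell^2+n^{-1/4},\qquad\nabla\le o(1)+C_1\chi^3/n,\tag{6.2}$$
$$-2/\chi\le\theta-1\le C\varepsilon_n,\tag{6.3}$$
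*with absolute constants. Moreover, there are functions $\kappa_{xv}\ge0$, independent of $W$ and $y$, with $\|\kappa_{xv}\|_1\le C\varepsilon_n$ and*
$$-C\mathbf 1_{v\in A}Pg(v)-\langle\kappa_{xv},g\rangle\le(\vec g-\theta\mathcal B\vec g)(x,v)\le\mathbf 1_{v=y}.\tag{6.4}$$

**Proof:** Assume first that $\theta\le1+1/t_0$. The upper bound in (6.4) follows from Corollary 5.2(v), applied in $W\setminus x$. Take $W=V$, start from $\tau(u,y)\le\mathbf 1_{u=y}+\hat p\sum_{v\sim u}\vec g(u,v)$, and iterate. For $t\in\{t_0,t_0+1\}$ this gives $\tau\le C\ell+CP_t\tau$. Averaging over the two values of $t$ and using (H1) proves the first bound in (6.2). The other two follow by inserting it into each factor in turn, since the row sums of $\ell$ are $n^{o(1)}$.

The lower bound in (6.4) is immediate if $v\in A$ or $v=y$. Otherwise use Corollary 5.2(v) in $W\setminus x$, together with
$$\tau_{W\setminus\{x,v\}}(z,y)\ge\vec g(v,z)-\tau(z,x)g(x),$$
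which follows from part (iii). We obtain (6.4) with
$$\kappa_{xv}(a)=\mathbf 1_{a=x}\,\hat p\sum_{z\sim v,\,z\ne x}\tau(z,x)+\hat p^2\sum_{z,z'\sim v,\ z\ne z'}\tau(z,a)\tau(z',a).$$
Its total mass is at most $C\varepsilon_n$, by (6.2) and $\tau\le\tau^2$.

Now take $W=V$, sum (6.4) over $y$, and average over directed edges. The operator $\mathcal B$ preserves this average. By (6.1) and (6.2), the average of $\sum_y\vec g$ lies in $[\chi/2,\chi]$. This gives (6.3).

In particular, $\theta\le1+1/t_0$ implies $\theta<1+1/t_0$ for large $n$. Since $\theta$ is continuous in $\beta$ and vanishes at $\beta=0$, the initial assumption holds throughout the range. ∎

Note that (6.3) keeps $\beta$ bounded in this range.

### 6.2 Proof of Proposition 4.1

**Lemma 6.2.** *If $\nabla\le1$, then*
$$(1-\nabla)\chi^2\le\chi'\le\chi^2,\qquad E_\beta|\mathcal C|^2\ge\beta^2(1-\nabla)^2\chi^3.$$
*The bound $\chi'\le\chi^2$ holds for all $\beta$.*

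**Proof:** The upper bound follows by summing Corollary 5.2(ii). Put
$$\Pi=E_\beta\sum_{v,y}P(v,\mathcal C)\,\tau_{V\setminus\mathcal C}(v,y).$$
By (4.1) and FKG, $\chi'\ge\Pi$. By Corollary 5.2(iii) and (iv),
$$\Pi\ge\chi^2-\chi\sum_{z,v,a}P(z,v)\tau(v,a)\phi_\beta(z,a\in\mathcal C)\ge(1-\nabla)\chi^2.$$

The variance of $|\mathcal C|$ is the expected sum of the squared jumps of $E[|\mathcal C|\mid\mathcal F_t]$. The expected number of jumps is at most $\chi$. Their expected sum is
$$E\int(G_t1)(w_t)\,dt\ge E\int(T_t1)(w_t)\,dt=E\int(\tau_{V\setminus\mathcal C}1)(w_t)\,dt=\beta\Pi.$$
Here we used $T_t=E[\tau_{V\setminus\mathcal C}\mid\mathcal F_t]$ and the equality case of (5.5). The Cauchy–Schwarz inequality completes the proof. ∎

**Proof of Proposition 4.1:** Write $\omega=\omega_n$. Integrating $\chi'\le\chi^2$ gives $\beta_\omega\ge1-1/\chi\to1$, and $\nabla\to0$ by (6.2). By Lemmas 6.2 and 5.3(ii),
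$$ES_2=\omega^{-1},\qquad ES_3=(1+o(1))\omega^{-3}.$$
By Lemma 5.3(i) and (iii),
$$\mathrm{Var}\,S_2\le ES_4\le C\omega^{-5},\qquad\mathrm{Var}\,S_3\le ES_6\le C\omega^{-9}.$$
Hence $1/S_2=\omega+O_{\mathbb P}(\omega^{-1/2})$ and $\omega^3S_3\to1$ in probability. Also $x_1\le S_6^{1/6}=O_{\mathbb P}(\omega^{-3/2})$. ∎

### 6.3 Proof of Proposition 4.2

Choose $\omega_0\ge1$ with $C_1\omega_0^{-3}\le1/10$. By Lemma 6.2 and (6.2), the function $y=n^{1/3}/\chi$ satisfies
$$1-o(1)-C_1y^{-3}\le-n^{-1/3}\frac{dy}{d\beta}\le1\qquad\text{when }y\ge\omega_0.$$
So for fixed $\Omega\ge\omega\ge\omega_0$ and large $n$,
$$\Omega-\omega\le n^{1/3}(\beta_\omega-\beta_\Omega)\le\Omega.\tag{6.5}$$
The left inequality also holds when $\Omega$ depends on $n$.

Put a constant field $h$ on $V$, and let $m(\beta,h)$ be the common value of the $m_x$.

**Step 1: the magnetization and the cluster size.** For a set $K\ni x$, the probability $\phi_{V,h}(\mathcal C_x=K,\ x\not\leftrightarrow\star)$ is a constant times $Z_{V\setminus K,h}/Z_{V,h}$. By (5.1) and monotonicity, its logarithmic derivative in $h$ is at most $-|K|$. It is therefore at most $e^{-h|K|}\phi_\beta(\mathcal C_x=K)$.

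This bounds $1-m$ by $E_\beta e^{-h|\mathcal C|}$, and $\sum_yT(x,y)$ by $E_\beta[|\mathcal C|e^{-h|\mathcal C|}]$. Integrating (5.3) in $h$ and using $N\le\tau$, we find
$$E_\beta[1-e^{-h|\mathcal C|}]\le m(\beta,h)\le r\chi h+(1-r)E_\beta[1-e^{-h|\mathcal C|}].\tag{6.6}$$

**Step 2: a gain below the window.** Let $\chi_0=\chi(\beta_\Omega)=n^{1/3}/\Omega$. At $\beta_\Omega$, for large $n$, we have $E|\mathcal C|^2\ge\chi_0^3/2$ and $E|\mathcal C|^3\le C\chi_0^5$. Thus
$$E[1-e^{-h|\mathcal C|}]\le\chi_0h-\chi_0^3h^2/4+C\chi_0^5h^3.$$
For a small absolute constant $c\in(0,1)$, this is at most $(1-c/8)\chi_0h$ at $h=c\chi_0^{-2}$. By concavity, the left side obeys the same bound for all larger $h$. With $\gamma=(1-r)c/8>0$, (6.6) gives
$$m(\beta_\Omega,h)\le(1-\gamma)\chi_0h\qquad\text{for }h\ge\chi_0^{-2}.\tag{6.7}$$

**Step 3: crossing the window.** Take $\Omega\ge4\omega/\gamma$, $\beta\in I_\omega$, $h=\chi_0^{-2}$ and $\mu=m(\beta,h)$. Corollary 5.2(i) gives $\partial_\beta m\le m\,\partial_hm$. So $y(t)=m(\beta-t,h+t\mu)$ satisfies $y'\ge(\mu-y)\partial_hm$ and $y(0)=\mu$. Hence $y\ge\mu$. Taking $t=\beta-\beta_\Omega$ and using (6.5) and (6.7),
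$$\mu\le(1-\gamma)\chi_0(h+t\mu)\le\chi_0^{-1}+(1-\gamma)(1+2\omega/\Omega)\mu.$$
Therefore $\mu\le2/(\gamma\chi_0)$.

**Step 4: conclusion.** By (6.6),
$$E_\beta\big[|\mathcal C|;\,|\mathcal C|\le n^{2/3}\Omega^{-2}\big]\le2\mu/h\le4n^{1/3}/(\gamma\Omega).$$
Letting $\Omega\to\infty$ gives the second claim.

For the first, let $\Phi(x)=(re^{-x}+e^{rx})/q$, which is at least $1+r^2x^2/(2q)$ for $x\ge0$. Summing over the edges to $\star$ gives
$$E_\beta\prod_K\Phi(h|K|)=e^{-nh}\frac{Z_{V,h}}{Z_{V,0}}=\exp\Big\{rn\int_0^hm(\beta,t)\,dt\Big\}\le e^{2\Omega^3/\gamma}.$$
The left side is at least $r^2h^2n\chi/(2q)$. With $\Omega$ fixed, this yields $\chi=O(n^{1/3})$. ∎

## 7 Proof of Proposition 4.3

Throughout this section $\omega$ is fixed and all estimates are uniform over $\beta\in I_\omega$. By Proposition 4.2, $\chi=\Theta(n^{1/3})$. Thus Lemma 6.1 applies, and $|\theta-1|\le C\varepsilon_n$.

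### 7.1 Flatness of the two-point function

**Lemma 7.1.** *There are numbers $\xi_n\to0$ and deterministic functions $f_u\ge0$ satisfying, uniformly in $u$,*
$$\|f_u\|_1\le n^{o(1)},\qquad\|\tau^2f_u\|_\infty+\|\tau^2Pf_u\|_\infty\to0,\tag{7.1}$$
*with the following property. For every state $(W,h)$, every $u\notin W$ and every $w\in W$,*
$$|(DG)(u,w)|\le f_u(w)+\frac\chi n\big(\xi_n+\langle f_u,m\rangle\big).\tag{7.2}$$

**Proof:** Let $\nu=\sum_{t=1}^{t_0+1}P_t(u,\cdot)$, so that $\nu\le2(P\ell)(u,\cdot)$. We first show that there is $\eta\ge0$, independent of $W$ and with $\|\eta\|_1\to0$, such that every $g=\tau_Wk$ with $k\ge0$ satisfies
$$|Dg(u)|\le\langle\nu,k\rangle+C\sum_{v\notin W}\nu(v)Pg(v)+\langle\eta,g\rangle.\tag{7.3}$$
It suffices to take $k=\mathbf 1_y$ with $y\in W$. Let $(Y_t)$ be non-backtracking walk from $u$, and put $e_t=E\,\vec g(Y_{t-1},Y_t)$. Since $u\notin W$, we have $e_1=Pg(u)$. By (6.4),
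$$|e_t-e_{t+1}|\le P_t(u,y)+CE[\mathbf 1_{Y_t\notin W}Pg(Y_t)]+E\langle\kappa_{Y_{t-1}Y_t},g\rangle+C\varepsilon_nEg(Y_{t+1}).$$
Sum over $t\le t_0$. The last two terms then pair $g$ with a nonnegative function of mass $O(t_0\varepsilon_n)=o(1)$. Two further errors have the same form, with mass $o(1)$:

- replacing $e_t$ by $Eg(Y_t)$ for $t=t_0,t_0+1$, by (6.1);
- replacing the average of these two quantities by $n^{-1}\sum_vg(v)$, by (H1).

This proves (7.3).

Apply (7.3) in $W_\infty$ to the random $g$ of Lemma 5.4, and take expectations:
$$|(DG)(u,w)|\le\nu(w)+C\sum_{z,z'}\big(\nu(z)+\nu(z')\big)P(z,z')\,\tau(w,z)\,m_{z'}+(\tau\eta)(w).$$
Insert $\tau\le C\ell+C\chi/n$, and use $m\le1$ in the terms containing $\ell$. This gives (7.2) with
$$f_u=C\ell(\nu+P\nu+\eta),\qquad\xi_n=C\|\eta\|_1.$$
Clearly $\|f_u\|_1\le Ct_0^2$. By (6.2), both supremum norms in (7.1) are at most
$$C\max P\ell^4+C\|\eta\|_1\max\ell^3+n^{-1/4}\|f_u\|_1,$$
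which tends to zero. ∎

By (7.1) and Lemma 5.3(ii), the cluster $\mathcal C=\mathcal C_u$ satisfies
$$E_\beta\Big[|\mathcal C|\,(Pf_u)(\mathcal C)+\frac\chi n|\mathcal C|^2\big(\xi_n+f_u(\mathcal C)\big)\Big]=o(\chi)+o(\chi^4/n)=o(n^{1/3}).\tag{7.4}$$
We use this estimate for both terms of (4.1).

### 7.2 The merging term

Since $F$ is regular, it suffices to prove that
$$E_\beta\sum_{K\ne K'}|D(K,K')|\,|K||K'|=o(n^{5/3}).\tag{7.5}$$
Given that $K$ is a cluster, the conditional mean of $\sum_{K'\ne K}D(K,K')^2$ is
$$\sum_{u\in K}\sum_{w\notin K}(D\tau_{V\setminus K})(u,w)\,D(w,K).$$
Use $|D(w,K)|\le P(w,K)+|K|/n$, and apply (7.2) in the state $(V\setminus K,0)$, where $m=\mathbf 1_K$. The conditional mean is then at most
$$\sum_{u\in K}\Big[(Pf_u)(K)+\fr{|K|}{n}\|f_u\|_1+2|K|\frac\chi n\big(\xi_n+f_u(K)\big)\Big].$$
Multiply by $|K|$ and sum over clusters. By (7.4) and $E_\beta|\mathcal C|^2=O(n)$,
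$$E_\beta\sum_{K\ne K'}|K|\,D(K,K')^2=o(n^{4/3}).$$

Fix $\epsilon>0$. Conditioning on $K$ also gives
$$E_\beta\sum_{K\ne K',\ |K|>\epsilon n^{2/3}}|K||K'|^2\le\frac{(n\chi)^2}{\epsilon n^{2/3}}=O(n^2/\epsilon).$$
By Cauchy–Schwarz, the terms of (7.5) with $|K|>\epsilon n^{2/3}$ contribute $o(n^{5/3})$.

Given $K$, the conditional mean of $\sum_{K'\neq K}|D(K,K')||K'|$ is at most $2\chi|K|$. So the other terms contribute at most $2\chi nE_\beta[|\mathcal C|;\,|\mathcal C|\le\epsilon n^{2/3}]$. Letting $\epsilon\to0$ and using Proposition 4.2 proves (7.5).

### 7.3 The covariance term

The covariances to be estimated sum to $\frac12\sum_u\mathrm{Cov}(F,D(u,\mathcal C_u))$. We bound each summand by exploring only the cluster of $u$. Put $M_t=E[|\mathcal C|\mid\mathcal F_t]$.

A merger of two blocks raises $S_2/2$ by the product of their rescaled sizes. Hence $S_2/2\pm F$ are both increasing functions of the partition. In the state at time $t$, monotonicity and Corollary 5.2(i) give
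$$|\Delta_wF|\le\tfrac12\Delta_wS_2\le\tfrac12n^{-4/3}\sum_{z,z'\in V}\partial_w\phi(z\leftrightarrow z')\le n^{-4/3}\chi M_t.$$
By (5.6) and (7.2),
$$|\mathrm{Cov}(F,D(u,\mathcal C))|\le n^{-4/3}\chi\,E\int M_t\Big[f_u(w_t)+\frac\chi n\big(\xi_n+E[f_u(\mathcal C)\mid\mathcal F_t]\big)\Big]dt.$$
FKG in the current state gives $M_t\,E[f_u(\mathcal C)\mid\mathcal F_t]\le E[|\mathcal C|f_u(\mathcal C)\mid\mathcal F_t]$. We may now remove the conditional expectations under the time integral. By (5.5), $\int f_u(w_t)\,dt\le\beta(Pf_u)(\mathcal C)$, and the total duration is at most $\beta|\mathcal C|$.

The expectation above is therefore at most $\beta$ times the left side of (7.4). Each covariance is $o(n^{-2/3})$, and their sum is $o(n^{1/3})$. Together with (7.5), this proves Proposition 4.3. ∎

## 8 Proof of Theorem 2.2

### 8.1 Comparison with the multiplicative coalescent

Given $\omega$, start at time $-\omega$ from the partition under $\phi_{\beta_\omega}$. Join each pair of vertices independently at rate $n^{-4/3}$. The rescaled block sizes $\mathbf X_n(s)$, $s\ge-\omega$, form a multiplicative coalescent. We denote its generator by $\mathcal A$, write $S_k(s)=S_k(\mathbf X_n(s))$, and put
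$$\Gamma_n(s)=\exp\Big\{\frac r2\int_{-\omega}^s(S_2(t)-\rho(t))\,dt\Big\}.$$

Let $\tilde E_s$ refer to the random-cluster model with couplings $\beta_\omega P(u,v)+(s+\omega)n^{-4/3}$. Summing (5.1) over all pairs gives a linear differential equation for its unnormalized law. The generator of that equation is $\mathcal A+\frac r2S_2$, up to an additive constant. By the Feynman–Kac formula for finite Markov chains,
$$\mathbb E[\Gamma_n(s)F(\mathbf X_n(s))]=\mathbb E\,\Gamma_n(s)\cdot\tilde E_sF.\tag{8.1}$$

By Corollary 5.2(ii), the susceptibility $\tilde\chi$ of this model satisfies $\tilde\chi'\le n^{-1/3}\tilde\chi^2$. Hence $\tilde\chi\le n^{1/3}/|s|$ for $s\in[-\omega,-1]$. In this range, Lemma 5.3(i) and (8.1) give
$$\tilde E_sS_2\le\rho(s),\qquad\tilde E_s\sum_ix_i^4e^{s^2x_i/4}\le C|s|^{-5},\qquad\mathbb E\,\Gamma_n(s)\le1.\tag{8.2}$$
For the last bound, note that the logarithmic derivative of $\mathbb E\,\Gamma_n$ is $\frac r2(\tilde E_sS_2-\rho)\le 0$.

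The initial edges and the added edges form a positively associated family. Both $\Gamma_n(s)$ and $S_4(s)$ are increasing functions of this family. So (8.1) and (8.2) also give
$$\mathbb E\,S_4(s)\le\tilde E_sS_4\le C|s|^{-5}.\tag{8.3}$$

In the next two lemmas, $\omega=\omega_n$ is as in Proposition 4.1.

**Lemma 8.1.** *The integral in (2.1) converges absolutely almost surely. For each $\lambda$, the pair $(\mathbf X_n(\lambda),\Gamma_n(\lambda))$ converges in distribution to $(\mathbf X(\lambda),\Gamma(\lambda))$.*

**Proof:** Proposition 4 of [3] states the following. Suppose that finite initial vectors satisfy $S_3/S_2^3\to1$ and $x_1/S_2\to0$, and that $t_n-1/S_2\to s$. Then the coalescent run for time $t_n$ converges in $l^2_\downarrow$ to $\mathbf X(s)$.

By Proposition 4.1 and the Feller property, the finite-dimensional distributions of $\mathbf X_n$ therefore converge to those of $\mathbf X$. Since $S_2$ is monotone in time, its integrals over bounded intervals converge jointly with them. It remains to control the integral near $-\infty$.

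The process $Y=1/S_2$ decreases by $2x_ix_j/(S_2(S_2+2x_ix_j))$ at rate $x_ix_j$. We have $\sum_{i<j}2x_i^2x_j^2=S_2^2-S_4$ and $S_3^2\le S_2S_4$. It follows that
$$0\le\mathcal AY+1\le3S_4Y^2,$$
and that the predictable quadratic variation of the martingale part grows at rate at most $2S_4Y^3$.

Let $\sigma$ be the first time $s$ at which $|Y(s)+s|>1$, and fix $L\ge2$. Before time $\sigma\wedge(-L)$ we have $Y\le2|s|$. By (8.3), up to this time the accumulated drift of $Y(s)+s$ has mean $O(L^{-2})$, and its quadratic variation has mean $O(L^{-1})$. Its initial value tends to zero in probability. Doob's inequality now gives
$$\limsup_n\mathbb P(\sigma\le-L)\le C/L.$$
On the event $\sigma>-L$ we have $|S_2(s)-\rho(s)|\le2/s^2$ for all $s\le-L$. By finite-dimensional convergence and right-continuity, $\mathbf X$ satisfies the same bound on $(-\infty,-L)$ with probability at least $1-C/L$. Letting $L\to\infty$ proves both claims. ∎

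**Lemma 8.2.** *For each $\lambda$ and each $R\ge1$, the variables $\Gamma_n(\lambda)\mathbf 1_{S_2(\lambda)\le R}$ are uniformly integrable.*

**Proof:** Since $S_2$ increases in time, it suffices to treat $\lambda\le-1$. For $s\le-1$ let
$$\vartheta=\frac{s^2}{4\sqrt R},\qquad\psi(x)=e^{\vartheta x\min(x,\sqrt R)}-1.$$
Then $\psi(x)/x$ is nondecreasing, and $\psi(x)\le\vartheta x^2+\vartheta^2x^4e^{s^2x/4}$. On the event $S_2\le R$ we have $e^{\vartheta S_2}=\prod_i(1+\psi(x_i))$. By Lemma 5.3(iii), (8.1) and (8.2), there is $C_0>1$ such that
$$\mathbb E\big[\Gamma_n(s)\,e^{\vartheta(S_2(s)-\rho(s))_+};\,S_2(s)\le R\big]\le C_0.\tag{8.4}$$

Let $\Psi(x)=x\min(x/L,1)$ and $y(s)=\mathbb E[\Psi(\Gamma_n(s));\,S_2(s)\le R]$. Then $y\le1$ and $y(-\omega)\le1/L$. The indicator is nonincreasing in $s$, and $0\le x\Psi'(x)\le2\Psi(x)$. So for almost every $s$ with $y(s)>0$,
$$y'\le\mathbb E[\Psi(\Gamma_n)(S_2-\rho)_+;\,S_2\le R]\le\frac y\vartheta\log\frac{C_0}y.$$
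The second step uses Jensen's inequality, the bound $\Psi(x)\le x$, and (8.4). Since $\int_{-\infty}^{-1}ds/\vartheta=4\sqrt R$, integration gives
$$\log\frac{C_0}{y(\lambda)}\ge e^{-4\sqrt R}\log(C_0L).$$
Thus $\mathbb E[\Gamma_n(\lambda);\,\Gamma_n(\lambda)>L,\ S_2(\lambda)\le R]\le y(\lambda)$ tends to zero as $L\to\infty$, uniformly in $n$. ∎

Let $\mathcal T_R$ be the set of functions $F$ of the size vector such that $|F|\le R$, $F=0$ when $S_2>R$, and $F/R$ is regular. Put
$$\beta(s)=\beta_\omega+(s+\omega)n^{-1/3},\qquad z_n(s)=\exp\Big\{\frac r2\int_{-\omega}^s(E_{\beta(t)}S_2-\rho(t))\,dt\Big\}.$$

**Lemma 8.3.** *Fix $\omega\ge\omega_0$. Uniformly over $|\lambda|\le\omega$ and $F\in\mathcal T_\omega$,*
$$z_n(\lambda)\,E_{\beta(\lambda)}F=\mathbb E[\Gamma_n(\lambda)F(\mathbf X_n(\lambda))]+o(1).\tag{8.5}$$

**Proof:** For $-\omega\le s\le\lambda$, define
$$U_s(\mathbf x)=\mathbb E\Big[F(\mathbf X_n(\lambda))\,\Gamma_n(\lambda)/\Gamma_n(s)\ \Big|\ \mathbf X_n(s)=\mathbf x\Big].$$
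We claim that $U_s/C$ is regular for some $C=C(\omega)$.

Start one process from $\mathbf x$ and another from $\mathbf x$ with blocks $i$ and $j$ merged, using the same added edges. In the first process, let $Q_t$ be the product of the masses of the blocks containing $i$ and $j$, with $Q_t=0$ once they coincide. The two values of $S_2$ differ by $2Q_t\le S_2(t)$. Hence the two random variables inside the expectation differ by at most
$$C\Big(Q_\lambda+\int_s^\lambda Q_t\,dt\Big)\mathbf 1_{S_2(\lambda)\le\omega}.$$
The drift of $Q$ is at most $2S_2Q$. Therefore $\mathbb E[Q_t;\,S_2(t)\le\omega]\le e^{2\omega(t-s)}x_ix_j$, which proves the claim.

We have $\partial_sU_s+\mathcal AU_s+\frac r2(S_2-\rho)U_s=0$. By (4.1),
$$n^{-4/3}\sum_{\{u,v\}}\mathcal D_{uv}U_s=E_{\beta(s)}\mathcal AU_s+\tfrac r2\mathrm{Cov}(U_s,S_2).$$
Combining the two identities,
$$\frac d{ds}\big(z_n(s)E_{\beta(s)}U_s\big)=z_n(s)\,n^{-1/3}\sum_{\{u,v\}}D(u,v)\,\mathcal D_{uv}U_s.$$
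By Proposition 4.2, $z_n$ is bounded. So the right side is $o(1)$ by Proposition 4.3. Integrating over $[-\omega,\lambda]$ gives (8.5). ∎

### 8.2 Completing the proof of Theorem 2.2

By a diagonal argument, choose $\omega=\omega_n\to\infty$, with $\omega_n\le\log n$, so slowly that the uniform error in (8.5) still tends to zero. Define
$$\beta_c=\beta_{\omega_n}+\omega_nn^{-1/3}.$$
Then $\beta(\lambda)=\beta_c+\lambda n^{-1/3}$.

Fix $\lambda$ and a constant $\omega'\ge\max(\omega_0,|\lambda|)$. The left inequality in (6.5) shows that $\beta(\lambda)\le\max I_{\omega'}$ for large $n$. By monotonicity and Proposition 4.2,
$$E_{\beta(\lambda)}S_2\le C_\lambda.\tag{8.6}$$
Taking $\lambda=0$, we see that Lemma 6.1 applies at $\beta_c$. Since $\chi(\beta_c)\ge n^{1/3}/\log n$, it gives $\theta=1+O(\varepsilon_n)$ there, and so $\beta_c\to1$. On the hypercube $\varepsilon_n=O(d^{-2})$, and the identity $p=q\hat p/(1+r\hat p)$ yields the stated formula for $p_c$.

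Let $F=\Phi(S_2,\dots,S_k)$ with $\Phi$ smooth and compactly supported. When $S_2\le R$, merging $x_i$ and $x_j$ changes each of $S_2,\dots,S_k$ by at most $C_{k,R}\,x_ix_j$. Hence $F\in\mathcal T_{\omega_n}$ for large $n$. Lemmas 8.1–8.3 give
$$z_n(\lambda)\,E_{\beta(\lambda)}F\to\mathbb E[\Gamma(\lambda)F(\mathbf X(\lambda))],\tag{8.7}$$
and the limit is finite.

Apply this to a function $F_R$ of $S_2$ alone, with $0\le F_R\le1$ and $F_R=1$ on $\{S_2\le R\}$. By (8.6),
$$(1-C_\lambda/R)\limsup_nz_n(\lambda)\le\mathbb E[\Gamma(\lambda)F_R(\mathbf X(\lambda))]\le\liminf_nz_n(\lambda).$$
The left inequality shows that $z_n(\lambda)$ is bounded. Letting $R\to\infty$, we get $z_n(\lambda)\to\mathbb E\,\Gamma(\lambda)\in(0,\infty)$.

By (8.7), the sequence $(S_k(\mathbf C_n))_{k\ge2}$ now converges in distribution, in the product topology, to its counterpart under the claimed limit law.

Finally, the map $\mathbf x\mapsto(S_k(\mathbf x))_{k\ge2}$ is a homeomorphism of $l^2_\downarrow$ onto its image. Indeed, suppose that all $S_k(\mathbf x^{(j)})$ converge to $S_k(\mathbf x)$. Any coordinatewise subsequential limit has the same power sums as $\mathbf x$ for $k\ge3$, and therefore equals $\mathbf x$. Convergence of $S_2$ then gives convergence in $l^2$. This proves the theorem. ∎

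**Proof of Corollary 2.3:** For fixed $\lambda<0$ and large $n$, the bound $\chi'\le\chi^2$ gives $E_{\beta(\lambda)}S_2\le1/|\lambda|$. The first claim follows by monotonicity in $\beta$.

For the second, let $\psi$ be bounded, continuous and increasing. By positive association, $\Gamma_n(\lambda)\wedge L$ is positively correlated with $\psi$ of the first coordinate of $\mathbf X_n(\lambda)$. Let $n\to\infty$ and then $L\to\infty$. It follows that the first coordinate under the limit law of Theorem 2.2 stochastically dominates $X_1(\lambda)$. By the excursion description, $X_1(\lambda)\to\infty$ in probability as $\lambda\to\infty$. Monotonicity in $\beta$ completes the proof. ∎
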